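# Simultaneous uniformization for foliations of degree 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a measurable Riemann mapping theorem for foliations of degree 2 on the complex projective plane. We deduce a conjecture of Alvarez and Deroin: modulo projective transformations, the stability component of the Jouanolou foliation of degree 2 is a covering of the moduli space of curves of genus 3. This covering has infinite degree. We also obtain a topological criterion for structural stability.

## 1. Introduction and statement of the main theorem

Let $\mathbf F_d$ be the space of algebraic foliations of degree $d$ on the complex projective plane $\mathbb P^2$. It has dimension $d^2+4d+2$ and carries an action of $G=\mathrm{PGL}_3(\mathbb C)$. A foliation is *structurally stable* if it is topologically conjugate to all nearby foliations. A *stability component* is a connected component of the set of such foliations. For Kleinian groups and rational maps, Teichmüller theory describes stability components globally (Bers [Be1], McMullen–Sullivan [MS]). This paper gives a description of the same kind for foliations.

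The work of Ilyashenko [Il] and of Loray and Rebelo [LR] pointed to rigidity rather than stability. Let $\mathcal J_d$ be the Jouanolou foliation, defined by the homogeneous field $y^d\partial_x+z^d\partial_y+x^d\partial_z$. Alvarez and Deroin [AD] discovered that $\mathcal J_2$ is structurally stable and that its Fatou set is a disc bundle over the Klein quartic. Gehlawat [Ge] has recently proved stability in every degree; see also the survey [De].

These theorems are local in the parameter space: they rest on an inequality that is verified at $\mathcal J_d$ and persists nearby. The introduction of [AD] conjectures a global statement. The leaf space of the Fatou set should define a covering map from the stability component of $\mathcal J_2$ to the moduli space $\mathcal M_3=\mathcal T_3/\mathrm{Mod}_3$ of curves of genus 3. We prove this conjecture.

**Theorem.** *Let $\mathcal S\subset\mathbf F_2$ be the stability component of $\mathcal J_2$. The map that sends a foliation to the leaf space of its Fatou set is a covering of complex orbifolds*
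$$\mathcal S/G\longrightarrow\mathcal M_3 .$$
*More precisely, there are a subgroup $\Gamma\subset\mathrm{Mod}_3$ of infinite index and an isomorphism $\mathcal S/G\simeq\mathcal T_3/\Gamma$ that turn this map into the natural projection.*

*In particular, every compact Riemann surface of genus 3 is the leaf space of the Fatou set of infinitely many projectively inequivalent foliations, all topologically conjugate to $\mathcal J_2$.*

The tool that was missing is an analogue of the Ahlfors–Bers theorem [AB]. A holonomy-invariant Beltrami form always defines a new *transversely* holomorphic foliation, as in the work of Ghys, Gómez-Mont and Saludes [GGS]. But the complex structure of the ambient surface is lost in the process. Small holomorphic and transversely holomorphic deformations were compared by Gómez-Mont [GM] and by Girbau and Nicolau [GN], using Kodaira–Spencer theory. The conjecture requires arbitrarily large deformations, for which the foliation might degenerate.

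We show that in degree 2 the projective plane can be rebuilt after any such deformation (Theorem 2.1). This needs no dynamical hypothesis. It also shows that stability follows from a topological property of the leaf space (Theorem 2.2). The analogue of Theorem 2.1 is false in degree $d\ge4$ (§9).

## 2. Strategy for proving the covering theorem

A *Beltrami form* for a foliation $\mathcal F$ is a measurable, holonomy-invariant Beltrami differential on its transversals, of sup norm less than 1. A conjugacy *integrates* this form if it is quasiconformal on transversals, with the form as its Beltrami coefficient. Precise definitions are in §4.1.

**Theorem 2.1** (measurable Riemann mapping theorem). *Let $\mathcal F\in\mathbf F_2$ have a singular point that lies on no invariant line. Let $U\subset\mathbb C^n$ be a convex domain containing $0$, and let $(\mu_t)_{t\in U}$ be a holomorphic family of Beltrami forms for $\mathcal F$ with $\mu_0=0$.*

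*Then there are a holomorphic map $t\mapsto\mathcal F_t\in\mathbf F_2$ and conjugacies $h_t$ from $\mathcal F$ to $\mathcal F_t$ such that $h_0=\mathrm{id}$ and $h_t$ integrates $\mu_t$. The point $h_t(p)$ depends continuously on $(t,p)$ and holomorphically on $t$.*

Every Beltrami form $\mu$ belongs to such a family, namely $t\mu$ with $|t|<1/\|\mu\|_\infty$. The hypothesis on $\mathcal F$ holds if there is no invariant line. It also holds whenever the singularities are hyperbolic (Lemma 4.2).

Here is the idea. Each line through the singular point has exactly one further tangency with $\mathcal F$. These tangencies form a rational curve $P$, which is a section of the pencil of lines. We solve the Beltrami equation on every line of the pencil, and also on $P$, which serves as the base. The solutions fit together because, near $P$, the foliation has a first integral $x+z^2$ whose critical value on each line is the base coordinate $x$ itself. The result is a ruled surface, and we show that it is the blown-up plane.

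It is classical that this pencil turns a quadratic differential equation into an Abel equation [Co]. Deforming a branched covering by moving its critical values is the usual construction of Hurwitz spaces. Our proof combines the two.

The *wandering set* $\Omega(\mathcal F)$ is the union of the flow boxes in which distinct plaques lie in distinct leaves. It is open and saturated, and conjugacies preserve it. The transversals of these boxes make its leaf space $B(\mathcal F)$ a Riemann surface, possibly non-Hausdorff. A *wandering domain of genus $g$* is a saturated open subset of $\Omega(\mathcal F)$ whose leaf space is a compact, connected, Hausdorff surface of genus $g$.

**Theorem 2.2.** *A foliation of degree 2 with no invariant line and with a wandering domain of genus 3 is structurally stable.*

Indeed, Theorem 2.1 yields six effective deformation parameters, and $\dim\mathbf F_2-\dim G=6$ (§6). The same deformations give inverse branches of the period map on Teichmüller balls of a fixed radius, so this map is a covering (§7). The main theorem follows once the Fatou set of $\mathcal J_2$ is identified with its wandering set (§8).

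## 3. Notation

- $\mathrm{Sing}\,\mathcal F$: the finite singular set of $\mathcal F$.
- $T\mathcal F\simeq\mathcal O(1-d)$: the tangent bundle of a foliation of degree $d$.
- $s$: a singular point lying on no invariant line.
- $Y$: the blow-up of $\mathbb P^2$ at $s$, with exceptional curve $E$.
- $x:Y\to\mathbb P^1$: the ruling by lines through $s$, with fibres $Y_x$.
- $\mathcal G$: the foliation induced on $Y$.
- $P\subset Y$: the polar curve (Lemma 4.1).
- $\Omega(\mathcal F)$, $B(\mathcal F)$: the wandering set and its leaf space.
- $\bar h$: the map induced on leaf spaces by a conjugacy $h$.
- $\mathcal W$, $\mathcal W^{\#}$, $\widetilde{\mathcal W}$: the spaces of foliations defined in §7.

Statements of [AD] are numbered as in its arXiv version.

## 4. The pencil of lines through a singularity

### 4.1. Conjugacies and Beltrami forms

A *conjugacy* from $\mathcal F$ to $\mathcal F'$ is a homeomorphism $h$ of $\mathbb P^2$ that maps the singular set onto the singular set and leaves onto leaves. We give conjugacies the uniform topology. A *first integral* will mean a holomorphic submersion $v$ from a flow box to $\mathbb C$ whose fibres are the plaques. A leaf contains only countably many plaques of a flow box. So a conjugacy locally satisfies $v'\circ h=f\circ v$, where $v,v'$ are first integrals and $f$ is a local homeomorphism of $\mathbb C$.

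A Beltrami form $\mu$ assigns to every first integral $v$ a measurable function $\mu_v$ on the image of $v$. We require that the expressions $\mu_v\,d\bar v/dv$ agree on overlaps and that $\|\mu\|_\infty=\sup_v\|\mu_v\|_\infty<1$. Holomorphic dependence on parameters refers to this norm. The conjugacy $h$ *integrates* $\mu$ if every map $f$ as above is quasiconformal with coefficient $\mu_v$.

Let $C$ be a smooth connected holomorphic curve that is not invariant. The restrictions $v|_C$ are nonconstant, so the pullbacks of the differentials $\mu_v\,d\bar v/dv$ are defined almost everywhere. They form a Beltrami differential $\mu|_C$ on $C$, of norm at most $\|\mu\|_\infty$.

### 4.2. The polar curve

Let $\mathcal F\in\mathbf F_2$, and let $s$ be a singular point on no invariant line.

**Lemma 4.1.** *The curve $E$ is invariant under $\mathcal G$. There is a holomorphic section $P$ of the ruling with the following properties.*

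1. *Outside $P$, the foliation $\mathcal G$ is regular and transverse to the fibres.*
2. *Near a point of $P$ where $\mathcal G$ is regular, there are coordinates $(x,z)$ in which $P=\{z=0\}$ and $v=x+z^2$ is a first integral. Here $x$ is any given local coordinate on the base.*

*Proof.* In affine coordinates $(a,b)$ centred at $s$, the foliation is defined by a vector field with isolated zeros of the form
$$X=X_1+X_2+qR .$$
Here $X_i$ is homogeneous of degree $i$, $q$ is a quadratic form, and $R=a\partial_a+b\partial_b$.

Put $\alpha=\det(R,X_1)$ and $\beta=\det(R,X_2)$. These are binary forms of degrees 2 and 3. A common zero in $\mathbb P^1$ would give an invariant line through $s$, so there is none. In particular neither form vanishes identically.

The tangency curve of $\mathcal F$ with the pencil is the cubic $c\,\alpha(a,b)+\beta(a,b)=0$, in homogeneous coordinates $[a:b:c]$. Since $\alpha$ and $\beta$ have no common zero, its strict transform $P$ is a section of the ruling.

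For a suitable choice of affine coordinates, any given point of $Y$ lies in the chart $(x,a)$ with $b=xa$. In this chart $X$ becomes
$$\big(\alpha(1,x)+a\beta(1,x)\big)\,\partial_x+a\,\gamma(x,a)\,\partial_a ,$$
with $\gamma$ a polynomial. This field has isolated zeros and is tangent to $E=\{a=0\}$. Its first component is a reduced equation of $P$. This proves the invariance of $E$ and (1).

At a regular point of $P$, the leaf is tangent to the fibre, hence transverse to $P$. So there is a first integral $v$ that agrees on $P$ with the given base coordinate. The relation $Xv=0$ reads
$$a\gamma\,\partial_av=-(\alpha+a\beta)\,\partial_xv ,$$
where $a\gamma$ and $\partial_xv$ do not vanish. Thus $\partial_av$ vanishes to order exactly one along $P$. The difference between $v$ and the base coordinate therefore vanishes to order exactly two. It can be written $z^2$, which proves (2). ∎

A Beltrami form for $\mathcal F$ is also one for $\mathcal G$, because the invariant curve $E$ has measure zero in transversals. Neither $P$ nor any fibre $Y_x$ is invariant, so the form restricts to all these curves.

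**Lemma 4.2.** *Suppose that $\mathcal F\in\mathbf F_2$ has seven singular points, none with scalar linear part. Then one of them lies on no invariant line. This applies when all singularities are hyperbolic.*

*Proof.* At each singular point the form $\alpha$ is nonzero, so at most two invariant lines pass through it. An invariant line contains at most three singular points, as these are zeros of a nonzero section of $\mathcal O_{\mathbb P^1}(3)$. Two invariant lines meet at a singular point. Hence there are $k\le4$ invariant lines, and their union contains at most $3k-\binom k2\le6$ singular points. ∎

## 5. Integration of Beltrami forms

In this section we prove Theorem 2.1. We use the theorem of Ahlfors and Bers [AB] in the following form. A Beltrami differential of norm less than 1 on $\mathbb P^1$ is the coefficient of a unique quasiconformal homeomorphism fixing $0,1,\infty$. If the differential depends holomorphically on $t$, this homeomorphism is jointly continuous and is holomorphic in $t$ at each point.

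We shall build a new complex structure on the topological space $U\times Y$.

### 5.1. A classical lemma

Let $v$ be a first integral of $\mathcal G$. A *straightening* of $v$ is a function
$$w(t,p)=f_t(v(p)),$$
where $f_t$ is a quasiconformal embedding into $\mathbb C$ with coefficient $(\mu_t)_v$, jointly continuous and holomorphic in $t$. We allow $t$ to range over an open subset of $U$. Straightenings exist locally by the Ahlfors–Bers theorem.

The next fact is familiar from the construction of Bers fibre spaces [Be2].

**Lemma 5.1.** *Two straightenings are locally related by $w'=\phi(t,w)$, where $\phi$ is holomorphic and $\partial_w\phi\ne0$.*

*Proof.* Locally we can write $w=f_t(v)$ and $w'=g_t(v)$ with the same $v$. The function $\phi(t,w)=g_t(f_t^{-1}(w))$ is continuous and is conformal in $w$. Moreover $t\mapsto\phi(t,f_t(v))$ is holomorphic for each $v$.

Fix $(t_0,w_0)$ and a small $r>0$. Choose distinct points $v_1,v_2,\dots$ such that $|f_t(v_j)-w_0|<r/4$ for all $j$ and all $t$ near $t_0$. Let $\phi_m(t,\cdot)$ be the Lagrange polynomial interpolating $\phi(t,\cdot)$ at $f_t(v_1),\dots,f_t(v_m)$. It is holomorphic in $(t,w)$. Hermite's remainder formula on the circle of radius $r$ about $w_0$ gives
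$$|\phi-\phi_m|\le C\,(2/3)^m\qquad\text{for }|w-w_0|<r/4 .$$
So $\phi$ is holomorphic. ∎

### 5.2. The complex structure away from the singular fibres

Identify $P$ with $\mathbb P^1$ by means of $x$. Let $\xi_t:\mathbb P^1\to\mathbb P^1$ be the normalized quasiconformal homeomorphism with coefficient $\mu_t|_P$. We write $\xi=\xi_t(x)$ and regard $\xi$ as a map on $U\times Y$.

Let $Z=x(\mathrm{Sing}\,\mathcal G)$, a finite set, and let $Y^*=x^{-1}(\mathbb P^1\setminus Z)$.

**Lemma 5.2.** *The space $U\times Y^*$ has a complex structure with the following properties.*

1. *The map $(t,\xi)$ is a holomorphic submersion, and so is $(t,w)$ for every straightening $w$.*
2. *The conformal structure induced on $\{t\}\times Y_x$ is the one defined by $\mu_t|_{Y_x}$.*

*Proof.* Outside $P$, the pair $(x,v)$ is a local coordinate system. So $(t,\xi,w)$ is a topological chart. These charts are holomorphically compatible by Lemma 5.1.

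Near a point of $P$, take the coordinates of Lemma 4.1, with $v=x+z^2$. We work in affine coordinates on the source and target of $\xi_t$. Since $v=x$ on $P$, the function $(\mu_t)_v$ is exactly the coefficient of $\xi_t$. Hence
$$w=\xi_t(x+z^2)$$
is a straightening. This is the key point of the construction.

Let $(t,x)$ range over a small ball and $u$ over a small punctured disc. The function
$$\frac{\xi_t(x+u)-\xi_t(x)}{u}$$
is continuous and nowhere zero. Its winding number around $u=0$ is zero, because $\xi_t$ is an orientation-preserving homeomorphism. It therefore has a continuous square root $\rho(t,x,u)$. Put $\zeta=z\,\rho(t,x,z^2)$ for $z\ne0$, and $\zeta=0$ for $z=0$. Then
$$w=\xi+\zeta^2. \tag{5.1}$$

In particular $\zeta$ is continuous. The values of $t,\xi,\zeta$ determine $x$ and $z^2$ by (5.1). They then determine $z$, since $\zeta$ is odd in $z$ and vanishes only at $z=0$. By invariance of domain, $(t,\xi,\zeta)$ is a topological chart.

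By (5.1), this chart is holomorphically compatible with the charts outside $P$. The transition between two charts along $P$ is continuous, and is holomorphic outside $\{\zeta=0\}$. So it is holomorphic.

Property (1) can be read in the charts, using (5.1) and Lemma 5.1. Outside the single point $P\cap Y_x$, a straightening is a holomorphic coordinate for the new structure on $\{t\}\times Y_x$. It is quasiconformal with coefficient $\mu_t|_{Y_x}$ for the old one. A point is removable for quasiconformal maps, so (2) follows. ∎

### 5.3. Extension across the singular fibres

Let $x_0\in\mathbb P^1$ be any point, possibly in $Z$. Choose three points of $Y_{x_0}\setminus P$. Over a small disc $\Delta\ni x_0$, the leaves through them contain three disjoint graphs that avoid $P$. Write $x^{-1}(\Delta)=\Delta\times\mathbb P^1$, using the fibre coordinate $y$ in which these graphs are $y=0,1,\infty$.

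For every $x\in\Delta$, let $\eta_{t,x}$ be the normalized quasiconformal homeomorphism with coefficient $\mu_t|_{Y_x}$. Define
$$H_\Delta(t,x,y)=\big(t,\ \xi_t(x),\ \eta_{t,x}(y)\big).$$

**Lemma 5.3.** *The map $H_\Delta$ is a homeomorphism onto an open subset of $U\times\mathbb P^1\times\mathbb P^1$. It is holomorphic in $t$ for fixed $(x,y)$. Above $\Delta\setminus Z$, it is biholomorphic for the structure of Lemma 5.2.*

*Proof.* Holomorphic dependence on $t$ follows from the Ahlfors–Bers theorem. The map is injective, so for the first assertion it suffices to prove continuity.

Let $(t_k,x_k)\to(t,x)$. The maps $\eta_k=\eta_{t_k,x_k}$ are normalized and uniformly quasiconformal. Any subsequence therefore has a further subsequence converging uniformly to a normalized quasiconformal homeomorphism $\eta_\infty$.

Near a point of $Y_x\setminus P$, choose a straightening $w$. The maps $w_k(y)=w(t_k,x_k,y)$ are embeddings and converge to the embedding $w_\infty(y)=w(t,x,y)$. Each $\eta_k\circ w_k^{-1}$ is holomorphic, hence so is $\eta_\infty\circ w_\infty^{-1}$. Thus $\eta_\infty$ has coefficient $\mu_t|_{Y_x}$ almost everywhere, and $\eta_\infty=\eta_{t,x}$. This proves continuity, including at points with $x\in Z$.

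Above $\Delta\setminus Z$, the map $(t,\xi)$ is a proper holomorphic submersion whose fibres are spheres. It is therefore a locally trivial holomorphic $\mathbb P^1$-bundle [FG]. Our three graphs give holomorphic sections: each has a local equation $w=f_t(v_0)$ with $v_0$ constant, and $f_t(v_0)$ is holomorphic in $t$. Hence the fibre coordinate that sends these sections to $0,1,\infty$ is holomorphic. By Lemma 5.2(2), this coordinate is $\eta$. ∎

**Proposition 5.4.** *The charts $H_\Delta$ make $(t,\xi):U\times Y\to U\times\mathbb P^1$ a holomorphic $\mathbb P^1$-bundle, and $U\times E$ is a holomorphic section. On $U\times(Y\setminus\mathrm{Sing}\,\mathcal G)$, every straightening is holomorphic and is a submersion for each fixed $t$. The slice $t=0$ has its original complex structure.*

*Proof.* In a chart $H_\Delta$, the fibres above $Z$ become the sets
$$\xi=\xi_t(x_j),\qquad x_j\in Z .$$
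These are analytic hypersurfaces, since $t\mapsto\xi_t(x_j)$ is holomorphic.

The transition maps, the straightenings and the section $U\times E$ are all continuous. They are holomorphic outside these hypersurfaces by Lemmas 5.2 and 5.3. For $U\times E$ we use here that $E$ is invariant, so that it has local equations $w=f_t(v_0)$. By Riemann's extension theorem, they are all holomorphic everywhere.

Above $Z$, a regular point of $\mathcal G$ lies outside $P$. A straightening is then locally injective along the fibre, so it is a submersion there too. Finally, $H_\Delta$ is the identity for $t=0$. ∎

### 5.4. Recovering the projective plane

The complement of $U\times E$ is a holomorphic bundle of affine lines over $U\times\mathbb P^1$. It is a torsor under some line bundle $L$. For $t=0$ it is $\mathbb P^2\setminus\{s\}$, the total space of $\mathcal O(1)$.

Since $U$ is Stein and contractible,
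$$\mathrm{Pic}(U\times\mathbb P^1)=\mathbb Z\qquad\text{and}\qquad H^1(U\times\mathbb P^1,\mathcal O(1))=0 .$$
So $L\simeq\mathcal O(1)$ and the torsor is trivial. Our bundle is therefore isomorphic to $U\times Y$ with its product complex structure, by an isomorphism over $U$ that preserves $U\times E$. After composing with an automorphism of $Y$, we may assume that it is the identity for $t=0$.

Contracting $E$, we obtain a continuous family of homeomorphisms $h_t$ of $\mathbb P^2$ with $h_0=\mathrm{id}$. By Lemma 5.3, $h_t(p)$ is holomorphic in $t$.

The functions $w\circ h_t^{-1}$ define a regular holomorphic foliation on $\mathbb P^2\setminus h_t(\mathrm{Sing}\,\mathcal F)$. Its tangent line depends holomorphically on the point and on $t$. By Levi's extension theorem, it extends to an algebraic foliation $\mathcal F_t$ of some degree $d_t$. Three things remain to be checked.

*The degree is 2.* On a line avoiding $h_t(\mathrm{Sing}\,\mathcal F)$, the bundle $T\mathcal F_t$ has degree $1-d_t$ and varies continuously with $t$. So $d_t$ is locally constant, and $d_t=d_0=2$.

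*The map $t\mapsto\mathcal F_t$ is holomorphic.* Fix $t_0$. In the 15-dimensional space $H^0(T\mathbb P^2\otimes\mathcal O(1))$, the sections tangent to $\mathcal F_{t_0}$ form a line. This line is cut out by the tangency conditions at 14 suitable points outside $h_{t_0}(\mathrm{Sing}\,\mathcal F)$. For $t$ near $t_0$, tangency to $\mathcal F_t$ at the same points is a holomorphic linear system of rank 14. Its line of solutions is $\mathcal F_t$.

*The singular sets correspond.* We know that $\mathrm{Sing}\,\mathcal F_t\subset h_t(\mathrm{Sing}\,\mathcal F)$. For $p\in\mathrm{Sing}\,\mathcal F$, conservation of multiplicity shows that the Milnor number of $\mathcal F_t$ at $h_t(p)$ is locally constant in $t$. It is positive at $t=0$, so the inclusion is an equality.

Thus $h_t$ is a conjugacy. It integrates $\mu_t$, because the first integral $v'=w\circ h_t^{-1}$ satisfies $v'\circ h_t=f_t\circ v$. Theorem 2.1 is proved. ∎

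## 6. Wandering domains and structural stability

### 6.1. Deformations of a wandering domain

Let $D$ be a wandering domain of genus $g\ge2$, with quotient map $\pi:D\to B$.

**Lemma 6.1.** *A self-conjugacy $k$ of $\mathcal F$ that is close enough to the identity preserves $D$. The induced homeomorphism $\bar k$ of $B$ is homotopic to the identity.*

*Proof.* Since $\pi$ is open, there is a compact set $C\subset D$ with $\pi(C)=B$. If $k$ is close to the identity, then $k(C)\subset D$, and hence $k(D)\subset D$. The induced map $\bar k$ is continuous, injective and uniformly close to the identity. As $B$ is a closed connected surface, $\bar k$ is a homeomorphism homotopic to the identity. In particular $k(D)=D$. ∎

We need the following classical facts ([AW], [Le]). Let $U_B$ be the open unit ball, for the sup norm, in the $(3g-3)$-dimensional space of harmonic Beltrami differentials on $B$. Write $\mu_t$ for the differential corresponding to $t\in U_B$. Then $t\mapsto[\mu_t]$ is a biholomorphism onto an open subset of the Teichmüller space of $B$. This subset contains the class of every Beltrami differential of norm less than $1/3$. It therefore contains the Teichmüller ball about the base point of radius
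$$r_0=\tfrac12\log2 ,$$
*which does not depend on $B$.*

Pull $\mu_t$ back to $D$ and extend it by zero. Since $D$ is saturated, this gives a holomorphic family of Beltrami forms for $\mathcal F$. We call it the *Ahlfors–Weill family* of $D$.

### 6.2. Proof of Theorem 2.2

Apply Theorem 2.1 to the Ahlfors–Weill family, and consider the holomorphic map
$$\Psi:G\times U_B\to\mathbf F_2,\qquad\Psi(A,t)=A_*\mathcal F_t .$$

We claim that $(1,0)$ is isolated in its fibre. Suppose that $\Psi(A,t)=\mathcal F$ with $(A,t)$ close to $(1,0)$. Then $A\circ h_t$ is a self-conjugacy that is close to the identity and integrates $\mu_t$. Lemma 6.1 gives $[\mu_t]=[0]$. So $t=0$, and $A$ belongs to the algebraic group $\mathrm{Aut}(\mathcal F)$.

By Lemma 6.1 again, the identity component of this group acts on $B$ by biholomorphisms homotopic to the identity, hence trivially. Its Lie algebra thus consists of vector fields tangent to $\mathcal F$ on $D$, and therefore everywhere. Since $T\mathcal F=\mathcal O(-1)$ has no nonzero section, $\mathrm{Aut}(\mathcal F)$ is finite. The claim follows.

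The source and target of $\Psi$ both have dimension 14. A holomorphic map between manifolds of equal dimension is open at a point that is isolated in its fibre. So the image of $\Psi$ is a neighbourhood of $\mathcal F$, and it consists of foliations conjugate to $\mathcal F$. ∎

### 6.3. A consequence for the criterion of Alvarez and Deroin

Let $V$ be the divergence-free homogeneous field defining $\mathcal F$. Property $\mathcal P_B$ of [AD] says that $V$ vanishes only at the origin and that all critical points of $-\log\|\cdot\|$ along its trajectories are nondegenerate maxima. The stability theorem of [AD] also assumes a property $\mathcal P_S$ of the singularities. In degree 2 this second assumption can be dropped.

**Corollary 6.2.** *A foliation of degree 2 with property $\mathcal P_B$ is structurally stable.*

*Proof.* By [AD, Lemme 4.7 and Théorème 5.1], the critical points project to a compact real surface transverse to $\mathcal F$. Its saturation is a disc bundle over it, with the leaves as fibres.

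This surface is the transverse zero set of $\sum x_i\overline{V_i}$, a section of the smooth line bundle $\mathcal O(1)\otimes\overline{\mathcal O(2)}$ of degree $-1$. So one of its components has nonzero degree. By [AD, Lemme 11.3 and its proof], such a component has genus 3. By [AD, Lemme 11.4], a transverse surface of genus 3 excludes invariant algebraic curves. Theorem 2.2 now applies. ∎

## 7. The period map

Let $\mathcal W$ be the set of foliations $\mathcal F\in\mathbf F_2$ with no invariant line for which $\Omega(\mathcal F)$ itself is a wandering domain of genus 3.

**Theorem 7.1.** *The set $\mathcal W$ is a union of stability components. For each such component $\mathcal C$, there are a subgroup $\Gamma\subset\mathrm{Mod}_3$ of infinite index and an isomorphism of complex orbifolds $\mathcal C/G\simeq\mathcal T_3/\Gamma$. This isomorphism turns $\mathcal F\mapsto B(\mathcal F)$ into the projection to $\mathcal M_3$.*

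### 7.1. Framed foliations

A foliation $\mathcal F\in\mathcal W$ is stable by Theorem 2.2. By Jouanolou's theorem [Jo], it is therefore conjugate to a foliation with seven singular points and no invariant algebraic curve.

Both properties are invariant under conjugacy. For the second, recall that by the theorems of Remmert–Stein and Chow, a leaf has algebraic closure of dimension one exactly when it is closed in the regular set. Consequently every conjugate of $\mathcal F$ belongs to $\mathcal W$. A stability component lies in a single conjugacy class, so $\mathcal W$ is a union of stability components.

The seven singular points are nondegenerate, so they vary holomorphically with the foliation. No three are collinear, since a non-invariant line has only two tangencies.

A *framed foliation* is an element of $\mathcal W$ with a numbering $s_1,\dots,s_7$ of its singular points such that $(s_1,\dots,s_4)$ is the standard projective frame. Framed foliations form a complex manifold $\mathcal W^\#$ of dimension 6. The symmetric group $\mathfrak S_7$ acts on it by renumbering the points and then applying the element of $G$ that restores the frame. As orbifolds,
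$$\mathcal W/G=\mathcal W^\#/\mathfrak S_7 .$$

Let $\mathcal F\in\mathcal W^\#$ and $B=B(\mathcal F)$. Apply Theorem 2.1 to the Ahlfors–Weill family. Number the singular points of $\mathcal F_t$ by means of $h_t$, and compose $h_t$ with the element of $G$ that restores the frame. We obtain a holomorphic map
$$\Phi_{\mathcal F}:U_B\to\mathcal W^\#,\qquad\Phi_{\mathcal F}(0)=\mathcal F .$$
It comes with a continuous family of conjugacies from $\mathcal F$ to $\Phi_{\mathcal F}(t)$, still denoted $h_t$, that integrate $\mu_t$ and satisfy $h_0=\mathrm{id}$.

**Lemma 7.2.** *The map $\Phi_{\mathcal F}$ is a local biholomorphism at $0$.*

*Proof.* Suppose that $\Phi_{\mathcal F}(t)=\Phi_{\mathcal F}(t')$ with $t,t'$ small. Lemma 6.1, applied to $h_{t'}^{-1}h_t$, shows that $\bar h_t$ and $\bar h_{t'}$ are homotopic. Hence $[\mu_t]=[\mu_{t'}]$ and $t=t'$. An injective holomorphic map between manifolds of equal dimension is an open embedding. ∎

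### 7.2. Marked foliations

Fix a closed oriented surface $\Sigma$ of genus 3. Let $\widetilde{\mathcal W}$ be the set of pairs $(\mathcal F,m)$, where $\mathcal F\in\mathcal W^\#$ and $m$ is a homotopy class of orientation-preserving homeomorphisms $\Sigma\to B(\mathcal F)$.

By Lemma 7.2, the formula
$$\widetilde\Phi_{\mathcal F,m}(t)=\big(\Phi_{\mathcal F}(t),\ \bar h_t\circ m\big)\tag{7.1}$$
defines local trivializations of $\widetilde{\mathcal W}\to\mathcal W^\#$.

To compare them, let $k_a$ and $k'_a$ be two continuous families of conjugacies, from two fixed elements of $\mathcal W$ to the same variable foliation. By Lemma 6.1, the homotopy class of $(\bar k'_a)^{-1}\bar k_a$ is locally constant in $a$. This has two consequences. First, the trivializations are compatible, so $\widetilde{\mathcal W}\to\mathcal W^\#$ is a principal $\mathrm{Mod}_3$-covering, possibly disconnected. Second, a marking transported by any continuous family of conjugacies varies continuously.

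In particular $\widetilde{\mathcal W}$ is a Hausdorff complex manifold, and (7.1) is holomorphic on the *whole* of $U_B$. Define the period map
$$\mathrm{Per}:\widetilde{\mathcal W}\to\mathcal T_3,\qquad\mathrm{Per}(\mathcal F,m)=[B(\mathcal F),m].$$

**Proposition 7.3.** *The map $\mathrm{Per}$ sends each connected component of $\widetilde{\mathcal W}$ biholomorphically onto $\mathcal T_3$.*

*Proof.* Use $m$ to identify $\mathcal T_3$ with the Teichmüller space of $B(\mathcal F)$. Since $h_t$ integrates $\mu_t$,
$$\mathrm{Per}\big(\widetilde\Phi_{\mathcal F,m}(t)\big)=[\mu_t]\qquad(t\in U_B).$$
Together with Lemma 7.2, this shows that $\mathrm{Per}$ is a local biholomorphism. It also shows that each point of $\widetilde{\mathcal W}$ lies on a holomorphic section of $\mathrm{Per}$ defined over the ball of radius $r_0$ about its image.

Let $O\subset\mathcal T_3$ be a connected open set of diameter less than $r_0$. Every point above $O$ lies on a section over $O$. These sections have open images, and two of them that meet are equal. So $O$ is evenly covered, and $\mathrm{Per}$ is a covering. The proposition follows because $\mathcal T_3$ is simply connected. ∎

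### 7.3. The covering group

The action of $\mathfrak S_7$ lifts to $\widetilde{\mathcal W}$, markings being transported by the projective maps that restore the frame. It commutes with the action of $\mathrm{Mod}_3$, and the quotient by $\mathfrak S_7\times\mathrm{Mod}_3$ is $\mathcal W/G$. The period map is $\mathfrak S_7$-invariant and $\mathrm{Mod}_3$-equivariant.

Choose a component $\widetilde{\mathcal C}$ above $\mathcal C/G$, and let $\Lambda\subset\mathfrak S_7\times\mathrm{Mod}_3$ be its stabilizer. Then $\mathcal C/G=\widetilde{\mathcal C}/\Lambda$. Let $\Gamma$ be the image of $\Lambda$ in $\mathrm{Mod}_3$. By Proposition 7.3, the following two lemmas complete the proof of Theorem 7.1.

**Lemma 7.4.** *The projection $\Lambda\to\Gamma$ is injective.*

*Proof.* Suppose that $(\sigma,1)\in\Lambda$ with $\sigma\ne1$. This element preserves $\mathrm{Per}$, so it fixes $\widetilde{\mathcal C}$ pointwise. Thus every foliation in some open set of foliations with numbered singular points has a projective automorphism $A$ with $A(s_j)=s_{\sigma(j)}$ for all $j$.

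Choose $i$ with $\sigma(i)\ne i$, and four indices $j$ with $j\ne i$ and $\sigma(j)\ne i$. These four pairs of points determine $A$. So $s_i=A^{-1}(s_{\sigma(i)})$ is determined by the other six singular points.

On the other hand, a foliation of degree at least 2 with nondegenerate singularities is determined by its singular set [GK]. The map $\mathcal F\mapsto(s_1,\dots,s_7)$ is therefore an injective holomorphic map between manifolds of dimension 14. Its image is open, which is a contradiction. ∎

**Lemma 7.5.** *The subgroup $\Gamma$ has infinite index.*

*Proof.* Every holomorphic function on $\mathcal M_3$ is constant, because its Satake compactification has boundary of codimension at least two [HM, §2.C]. If $\Gamma$ had finite index, the same would hold on $\mathcal T_3/\Gamma$. Indeed, the elementary symmetric functions of the finitely many translates of a function would descend to $\mathcal M_3$.

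Let $b_i=\mathrm{tr}^2/\det$, evaluated on the linear part of the foliation at $s_i$, be the Baum–Bott indices. Their symmetric polynomials are holomorphic on $\mathcal C/G$, so they would be constant. They are also rational functions on the irreducible variety $\mathbf F_2$, in which $\mathcal C$ is open. Hence the indices would take only finitely many values on foliations with nondegenerate singularities. This is false, since the linear part $X_1$ in §4.2 can be chosen freely. ∎

## 8. Proof of the main theorem

### 8.1. The wandering set of $\mathcal J_2$

**Lemma 8.1.** *The Fatou set of $\mathcal J_2$ equals $\Omega(\mathcal J_2)$, and $\mathcal J_2\in\mathcal W$.*

*Proof.* The foliation $\mathcal J_2$ has no invariant line [Jo]. By the main theorem of [AD], its Fatou set $D$ is a disc bundle over the Klein quartic, with the leaves as fibres. So $D\subset\Omega(\mathcal J_2)$, and we must prove the reverse inclusion.

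Let $p\notin D$ be a regular point. We use the following facts from [AD, Corollaire 6.3 and proof of Proposition 7.1]. There is a real flow $\varphi^\tau$ tangent to the leaves for which the forward orbit of $p$ stays in a compact subset of the regular set. Along any segment of this orbit, the derivative of the holonomy grows exponentially with the duration, with uniform constants.

Choose $\tau$ so large that the holonomy along every such segment of duration $\tau$ has derivative of modulus at least 4. Put $p_n=\varphi^{n\tau}(p)$. Let $T_n$ be the disc of radius $r$ centred at $p_n$ in the projective line orthogonal to the leaf.

By compactness, for $r$ small enough, every backward holonomy $T_{n+1}\to T_n$ is defined and contracts distances by a factor of at least 2. So every leaf that meets $T_n$ also meets $T_0$ within distance $2^{-n}r$ of $p$.

Let $q$ be a limit point of $(p_n)$. Every leaf passing close to $q$ meets infinitely many of the discs $T_n$. Choose one such leaf that does not contain $p$. It meets every flow box around $p$ in infinitely many plaques. Hence $p\notin\Omega(\mathcal J_2)$. ∎

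### 8.2. Conclusion

By Lemma 8.1 and Theorem 7.1, the stability component $\mathcal S$ is a component of $\mathcal W$.

The Fatou set in the sense of Asuke [As], recalled in [AD, §7], is defined solely by the domains to which holonomy maps extend. Conjugacies therefore preserve it, as they preserve the wandering set. So the Fatou set of every $\mathcal F\in\mathcal S$ is $\Omega(\mathcal F)$, and the map in the main theorem is $\mathcal F\mapsto B(\mathcal F)$. Theorem 7.1 gives the isomorphism $\mathcal S/G\simeq\mathcal T_3/\Gamma$.

The fibres of $\mathcal T_3/\Gamma\to\mathcal M_3$ are infinite, because $\Gamma$ has infinite index and the stabilizers in $\mathrm{Mod}_3$ of points of $\mathcal T_3$ are finite. This proves the last assertion. ∎

### 8.3. The shape of the stability component

Framing turns the orbifold $\mathcal S/G$ into a domain in affine space, whose geometry we can now describe.

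**Corollary 8.2.** *The points $s_5,s_6,s_7$ embed each component of $\mathcal W^\#$ as a domain of holomorphy in $\mathbb C^6$. This domain is aspherical and complete Kobayashi hyperbolic. Its universal cover is $\mathcal T_3$, and its Kobayashi metric is the Teichmüller metric of the curves $B(\mathcal F)$.*

*Proof.* The three points lie in the affine plane complementary to the line through $s_1$ and $s_2$, and they determine the framed foliation [GK]. This gives an open embedding in $\mathbb C^6$. By Proposition 7.3, the universal cover is the contractible space $\mathcal T_3$. Its Kobayashi metric is the complete Teichmüller metric, by Royden's theorem [Ro]. Complete hyperbolicity passes to the base of a covering, and a complete hyperbolic domain in $\mathbb C^n$ is pseudoconvex [Ko]. ∎

## 9. Degree $d>2$ and remaining questions

**Proposition 9.1.** *For $d\ge4$, the conclusion of Theorem 2.1, with $\mathbf F_d$ in place of $\mathbf F_2$, fails for $\mathcal J_d$.*

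*Proof.* By [Ge, Theorem 1.2], the foliation $\mathcal J_d$ has a wandering domain of genus $g=d(d+1)/2$. Suppose that its Ahlfors–Weill family could be integrated as in Theorem 2.1. The argument of §6.2 would give a holomorphic map $G\times U_B\to\mathbf F_d$ with an isolated point in a fibre. This forces
$$8+(3g-3)\le d^2+4d+2 ,$$
that is, $(d-2)(d-3)\le0$. ∎

In degree 3 the dimensions agree, and it is natural to ask whether the stability component of $\mathcal J_3$ covers $\mathcal M_6$. Our proof does not decide this. A line through a singular point then has two further tangencies, and they induce two Beltrami differentials on the base of the pencil, which need not agree.

We have also not determined the group $\Gamma$ of the main theorem. It has infinite index, and it contains a copy of $\mathrm{Aut}(\mathcal J_2)$, of order 21. We do not know whether it is finite.
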